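\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,times}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^{n-1}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\intd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\epi}{epi}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{A Hadwiger Theorem for Upper Semicontinuous Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the upper semicontinuous, rigid motion invariant valuations on the convex bodies of $\R^n$. Up to a multiple of the volume, each of them is the integral of a unique continuous function of the generalized principal curvatures, and the functions which occur are precisely those which are quasiconcave in the sense of Morrey. Previously such a classification was known only in the plane. Ludwig's planar theorem and the characterization of affine surface area by Ludwig and Reitzner are recovered as special cases. As an application, we obtain Crofton formulae for all these valuations and arbitrary convex bodies.
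\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

\emph{Hadwiger's characterization theorem} \cite{Had57} is the structural result behind classical integral geometry. Let $\cK^n$ be the space of convex bodies (non-empty compact convex sets) in $\R^n$ with the Hausdorff metric. A function $Z:\cK^n\to\R$ is a \emph{valuation} if
\[
Z(K\cup L)+Z(K\cap L)=Z(K)+Z(L)
\]
whenever $K,L,K\cup L\in\cK^n$. Hadwiger showed that every continuous and rigid motion invariant valuation has the form
\begin{equation}\label{eq:hadwiger}
Z=c_0V_0+\dots+c_nV_n,
\end{equation}
where $V_0,\dots,V_n$ are the \emph{intrinsic volumes}. The mean of such a valuation over all $k$-dimensional sections is a valuation of the same kind. This explains the classical Crofton formula, in which only a constant remains to be computed. The spherical and hyperbolic versions of \eqref{eq:hadwiger} have recently been established in \cite{Kno26b,WW26,Lot26} and \cite{Kno26c}.

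For a smooth body, $V_0,\dots,V_{n-1}$ are boundary integrals of the elementary symmetric functions of the principal curvatures. The local and tensor-valued versions, for which Hug and Weis \cite{HW16} proved Crofton formulae, are also affine in each single curvature. Integrals of nonlinear functions of the curvatures are not continuous, but many of them are \emph{upper semicontinuous}. The best known example is the \emph{affine surface area}, whose upper semicontinuity is due to Lutwak \cite{Lut91}. Further examples were given by Ludwig \cite{Lud01}.

In 1999, Ludwig and Reitzner \cite{LR99} proved that $V_0$, $V_n$ and the affine surface area generate all upper semicontinuous valuations which are invariant under translations and $\mathrm{SL}(n)$. They later removed the translation invariance \cite{LR10}. For the group of rigid motions, Ludwig \cite{Lud00} obtained a complete classification in the plane, where an arbitrary concave function of the curvature appears. See \cite{Lud23} for a survey. To our knowledge, the corresponding problem has remained open in every dimension $n\ge3$.

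The purpose of this article is to solve it. We show that the upper semicontinuous, rigid motion invariant valuations on $\cK^n$ are exactly the functionals
\[
Z(K)=c\,V_n(K)+\int_{\partial(K+B^n)}f(\lambda_1,\dots,\lambda_{n-1})\,\intd\cH^{n-1}.
\]
Here $B^n$ is the unit ball, the $\lambda_i\in[0,1]$ are the principal curvatures of the parallel body $K+B^n$, and $f$ is continuous, symmetric and quasiconcave in the sense of the calculus of variations \cite{Mor52,Mey65}. The valuations \eqref{eq:hadwiger} correspond to the functions $f$ which are affine in each variable. A Crofton formula for all these valuations follows.

A recent theorem of Knoerr \cite{Kno26a} reduces the problem to valuations which vanish on polytopes. In the settings of \cite{LR99,Lud00}, such a valuation also vanishes on lower-dimensional bodies, so it is additive under dissections by hyperplanes. This fails for rigid motions and $n\ge3$. For instance, the mean affine perimeter of the planar projections of $K$ is positive on discs. Cutting out a small piece of $\partial K$ then creates curved edges, whose contribution can be of larger order than that of the piece itself. We avoid these edges by intersecting $K$ with polytopes very close to $K$. The resulting bodies are polyhedral outside a small patch, and for such bodies the valuation is exactly additive. We take from \cite{LR99,Lud00} the idea of reassembling moved copies of small pieces and then applying semicontinuity. The density is constructed by $\Gamma$-convergence \cite{DM93} under a parabolic rescaling.

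The article is organized as follows. Section~\ref{sec2} contains notation and background. The results are stated in Section~\ref{sec3}, where we begin with the classification, turn to special cases and end with the Crofton formulae. The classification is proved in Section~\ref{sec4} and its consequences in Section~\ref{sec5}. Three lemmas on the integrands, which do not depend on the preceding proofs, are collected in Section~\ref{sec6}.

\section{Some Basic Tools}\label{sec2}

Throughout, $n\ge2$ and $d:=n-1$. Points of $\R^n$ are often written as $(y,t)\in\R^d\times\R$, and $e_n=(0,1)$. We write $\cP^n$ for the set of convex polytopes, $d_H$ for the Hausdorff metric, $|S|$ for the Lebesgue measure of $S\subset\R^d$, and $Q:=[0,1]^d$. The surface area of $\Sn$ is $\omega_n$. Rigid motions are orientation preserving, and valuations are zero on the empty set. For standard facts on convex bodies we refer to \cite{Sch14}.

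For a positive semidefinite $d\times d$ matrix $A$ let $q_A(y):=\frac12\,y\cdot Ay$. A symmetric function of $d$ variables is also regarded as a function of symmetric matrices, by evaluating it at their eigenvalues.

Let $K\in\cK^n$ have interior points. Coordinates are \emph{adapted} to $x\in\partial K$ if they arise from a rigid motion which takes $x$ to the origin and an inner unit normal at $x$ to $e_n$. The point $x$ is \emph{normal} if, in such coordinates, $\partial K$ is locally the graph of a function $q_A(y)+o(\|y\|^2)$. We then write $A=A_K(x)$. The eigenvalues of $A$ are the principal curvatures at $x$. By Aleksandrov's theorem, $\cH^d$-almost all boundary points are normal.

For arbitrary $K\in\cK^n$, the outer unit normal $\nu$ of $K+B^n$ is a Lipschitz map, and the principal curvatures $\lambda=(\lambda_1,\dots,\lambda_d)$ of $K+B^n$ lie in $[0,1]^d$. The numbers $\lambda_i/(1-\lambda_i)\in[0,\infty]$ are the \emph{generalized principal curvatures} of $K$. For a continuous symmetric function $f$ on $[0,1]^d$ we put
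\[
Z_f(K):=\int_{\partial(K+B^n)}f(\lambda)\,\intd\cH^d .
\]
Clearly $Z_f$ is rigid motion invariant, and $Z_f(tK)=O(t^d)$ as $t\to\infty$. If $K$ is of class $C^2_+$, then $Z_f(K)$ makes sense for every continuous $f$ on $(0,1)^d$, and
\begin{equation}\label{eq:density}
Z_f(K)=\int_{\partial K}F(A_K)\,\intd\cH^d,\quad
F(k):=f\Bigl(\frac{k_1}{1+k_1},\dots,\frac{k_d}{1+k_d}\Bigr)\prod_{i=1}^d(1+k_i).
\end{equation}
We call $F$ the \emph{boundary density} of $f$.

For $\eps>0$, the map $z\mapsto z+(\eps-1)\nu(z)$ from $\partial(K+B^n)$ onto $\partial(K+\eps B^n)$ is bi-Lipschitz. Almost everywhere, its Jacobian and the principal curvatures at the image point are
\begin{equation}\label{eq:parallel}
\prod_{i=1}^d(1-\lambda_i+\eps\lambda_i)=:\sum_{j=0}^d b_j(\lambda)\eps^{d-j}
\qquad\text{and}\qquad
\frac{\lambda_i}{1-\lambda_i+\eps\lambda_i}.
\end{equation}
The polynomials $b_0,\dots,b_d$ form a basis of the space of symmetric polynomials which are affine in each variable. The Steiner formula gives
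\begin{equation}\label{eq:steiner}
Z_{b_j}=\omega_{n-j}V_j,\qquad j=0,\dots,d.
\end{equation}

A continuous symmetric function $f$ on $(0,1)^d$ or $[0,1]^d$ is called \emph{Morrey concave} if
\begin{equation}\label{eq:morrey}
\int_Q f\bigl(A+D^2\varphi(y)\bigr)\,\intd y\le f(A)
\end{equation}
whenever $A$ is symmetric, $\varphi\in C_c^\infty(\inter Q)$, and all matrices $A+D^2\varphi(y)$, $y\in Q$, have their spectrum in $(0,1)$. Up to the sign and the restriction on the spectrum, this is the quasiconvexity of Morrey \cite{Mor52}, in the second order form of Meyers \cite{Mey65}.

Convergence of closed convex sets is understood in the sense of Kuratowski. We use the following standard facts about a sequence $M_j\to M$, where $M$ has interior points. A compact subset of $\inter M$ lies in $\inter M_j$ for large $j$. Limits of boundary points of the $M_j$ are boundary points of $M$. Finite intersections converge if the intersection of the limits has interior points. If $M=\epi q$ is the epigraph of a convex function $q:\R^d\to\R$, then the functions $y\mapsto\min\{t:(y,t)\in M_j\}$ converge to $q$ locally uniformly.

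We use one previous classification result.

\begin{lemma}[Knoerr \cite{Kno26a}]\label{lem:knoerr}
Every Borel measurable valuation on $\cP^n$ which is invariant under translations and $\mathrm{SO}(n)$ is a linear combination of $V_0,\dots,V_n$.
\end{lemma}

\section{Classification and Crofton Formulae}\label{sec3}

\subsection{The Characterization Theorem}

The main result is the following.

\begin{theorem}\label{thm:main}
A function $Z:\cK^n\to\R$ is an upper semicontinuous, rigid motion invariant valuation if and only if there are $c\in\R$ and a continuous, symmetric, Morrey concave function $f:[0,1]^{n-1}\to\R$ such that
\[
Z=c\,V_n+Z_f .
\]
The constant $c$ and the function $f$ are uniquely determined by $Z$.
\end{theorem}

Most of the work goes into the next statement. Its proof does not use Lemma~\ref{lem:knoerr}.

\begin{theorem}\label{thm:rep}
Let $Z:\cK^n\to\R$ be an upper semicontinuous, rigid motion invariant valuation which vanishes on $\cP^n$. Then $Z=Z_f$ for a continuous symmetric function $f:[0,1]^{n-1}\to[0,\infty)$ which vanishes at the vertices of the cube.
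\end{theorem}

The minors of $D^2\varphi$ have integral zero, so equality holds in \eqref{eq:morrey} for $f=b_j$. By Jensen's inequality,
\begin{equation}\label{eq:examples}
f=\Psi(b_0,\dots,b_d)
\end{equation}
is therefore Morrey concave for every continuous concave function $\Psi$ on $[0,1]^{n}$. The choice $f=b_0^{1/(n+1)}b_d^{n/(n+1)}$ gives the affine surface area $\Omega$ (see \cite{Hug96} for its representation by generalized curvatures). Conversely, a Morrey concave function is concave in each variable, by Lemma~\ref{lem:nec}. For $n\ge3$ we do not know a pointwise criterion equivalent to \eqref{eq:morrey}. Finding one is an instance of Morrey's problem of describing quasiconvexity.

\subsection{Some Special Cases}

For $d=1$, Morrey concavity is ordinary concavity. Hence Theorem~\ref{thm:main} contains Ludwig's theorem \cite{Lud00}, in the following form.

\begin{corollary}
The upper semicontinuous, rigid motion invariant valuations on $\cK^2$ are the functionals $cV_2+Z_f$ with $c\in\R$ and $f$ continuous and concave on $[0,1]$.
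\end{corollary}

We also recover the theorem of Ludwig and Reitzner \cite{LR99}.

\begin{corollary}\label{cor:affine}
Every upper semicontinuous valuation on $\cK^n$ which is invariant under translations and $\mathrm{SL}(n)$ has the form $c_0V_0+c_nV_n+c\,\Omega$ with $c\ge0$.
\end{corollary}

Next we determine the possible degrees of homogeneity.

\begin{corollary}\label{cor:hom}
Let $Z\neq0$ be an upper semicontinuous, rigid motion invariant valuation on $\cK^n$ which is homogeneous of degree $\alpha\in\R$. Then $\alpha\in[0,n-1]\cup\{n\}$. If $\alpha\in\{0,n-1,n\}$, then $Z$ is a multiple of $V_\alpha$. For every $\alpha\in(0,n-1)$ there is such a valuation which is not continuous.
\end{corollary}

\subsection{Crofton Formulae}

Let $G(n,k)$ and $A(n,k)$ be the linear and affine Grassmannians. Let $\nu_k$ be the invariant probability measure on $G(n,k)$, and let $\mu_k$ be the measure on $A(n,k)$ obtained by integrating over $L+t$ with $t\in L^\perp$ and $L\in G(n,k)$. For a function $f$ of $k-1$ variables and $E\in A(n,k)$, we write $Z_{f,E}$ for the functional $Z_f$ formed in $E$ as the ambient space. The restriction of the quadratic form $A$ to a subspace $U$ is denoted by $A|_U$.

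\begin{theorem}\label{thm:crofton}
Let $1<k<n$. Let $f$ be continuous, symmetric and Morrey concave on $[0,1]^{k-1}$, with boundary density $F$. Then
\[
\int_{A(n,k)}Z_{f,E}(K\cap E)\,\mu_k(\intd E)=Z_g(K)\qquad\text{for all }K\in\cK^n,
\]
where $g$ is continuous, symmetric and Morrey concave on $[0,1]^{n-1}$. For positive definite $A$, the boundary density of $g$ is
\[
\widehat F(A)=\frac{\omega_k\omega_{n-k}}{\omega_n}\int_{G(n-1,k-1)}\int_0^1
F\bigl(s^{-1}A|_U\bigr)\,s^k(1-s^2)^{\frac{n-k-2}{2}}\,\intd s\,\nu_{k-1}(\intd U).
\]
\end{theorem}

In the terminology of \cite{HW16}, this is a formula for intrinsic functionals. It also covers the extrinsic case, because by Theorem~\ref{thm:main} the restriction of an upper semicontinuous, rigid motion invariant valuation on $\cK^n$ to a $k$-flat $E$ has the form $cV_k+Z_{f,E}$. For example, the mean affine surface area of the $k$-dimensional sections has a boundary density proportional to $\int\det(A|_U)^{1/(k+1)}\,\nu_{k-1}(\intd U)$.

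\section{Proofs of the Main Results}\label{sec4}

Until the end of the proof of Theorem~\ref{thm:rep}, $Z$ is a valuation as in that theorem. Approximation by polytopes shows that $Z\ge0$. By Blaschke's selection theorem, $Z$ is bounded on bounded families of convex bodies.

\subsection{Auxiliary Results on Dissections}

A convex body $K$ is \emph{polyhedral at} $z\in K$ if it coincides with a polytope in a neighbourhood of $z$. Let $\Sigma(K)$ be the compact set of those points of $K$ at which this fails. Then $\Sigma(K)\subset\partial K$ and $\Sigma(K\cap L)\subset\Sigma(K)\cup\Sigma(L)$. If $\Sigma(K)=\emptyset$, then $K$ has finitely many extreme points and is a polytope.

The first two lemmas use only that $Z$ is a non-negative valuation vanishing on $\cP^n$.

\begin{lemma}\label{lem:add}
Let $M,M_1,\dots,M_m\in\cK^n$. Suppose that $\Sigma(M)$ is the disjoint union of the sets $\Sigma(M_i)$, and that $M$ coincides with $M_i$ in a neighbourhood of $\Sigma(M_i)$ for each $i$. Then $Z(M)=Z(M_1)+\dots+Z(M_m)$.
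\end{lemma}

\begin{proof}
Repeated cutting by the hyperplanes of a cubical grid gives
\[
Z(N)=\sum_\sigma(-1)^{n-\dim\sigma}Z(N\cap\sigma),\qquad N\in\cK^n,
\]
where $\sigma$ runs through the closed faces of the grid. If $\sigma$ misses $\Sigma(N)$, then $N\cap\sigma$ is empty or a polytope, and its term vanishes. If the grid is fine enough, each $\sigma$ meets at most one $\Sigma(M_i)$, and in that case $M\cap\sigma=M_i\cap\sigma$. The assertion follows by comparing the sums.
\end{proof}

The next lemma replaces dissections by hyperplanes. A \emph{tiling} is either a grid of closed cubes in $\R^n$, or the family of prisms $\sigma\times\R$ over a grid of closed cubes in $\R^d$.

\begin{lemma}\label{lem:split}
Let a tiling, a body $K\in\cK^n$ with interior points and $\delta>0$ be given. Then there are finitely many distinct tiles $\sigma$ and bodies $K_\sigma\in\cK^n$ such that
\[
Z(K)\le\sum_\sigma Z(K_\sigma),\qquad d_H(K_\sigma,K)\le\delta,\qquad
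\Sigma(K_\sigma)\subset\Sigma(K)\cap(\sigma+\delta B^n).
\]
\end{lemma}

\begin{proof}
First consider one hyperplane $\{\ell=0\}$, where $\ell$ is affine. Write $K=\{g\le1\}$, where $g$ is the gauge function of $K$ with respect to an interior point. For small $\eps>0$, the set
\[
K':=\{g-\eps(\ell+\delta/2)\le1\}
\]
is a convex body, and $K'\to K$ as $\eps\to0$. Moreover,
\[
K\cap\{\ell\ge0\}\subset\inter K',\qquad K'\cap\{\ell\le-\delta\}\subset\inter K.
\]
Choose a polytope $P$ close to $K'$ with $K\cap\{\ell\ge0\}\subset P\subset K'$, and put $K^+:=K\cap P$. This body can be made arbitrarily close to $K$. Near each of its points with $\ell\le-\delta$ it coincides with $P$. Hence $\Sigma(K^+)\subset\Sigma(K)\cap\{\ell\ge-\delta\}$. Define $K^-$ in the same way with $-\ell$. Then $K^+\cup K^-=K$, and so
\[
Z(K)=Z(K^+)+Z(K^-)-Z(K^+\cap K^-)\le Z(K^+)+Z(K^-).
\]

Now take finitely many hyperplanes of the tiling such that the tiles enclosed by them cover $K+B^n$. Subdivide $\R^n$ by these hyperplanes, one region at a time. At each step, apply the construction, with a sufficiently small $\delta$, to the body attached to the region being cut. The bodies attached to the outer regions are polytopes and can be discarded.
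\end{proof}

The following observation will dispose of infinite curvatures.

\begin{lemma}\label{lem:par}
For every $K\in\cK^n$ we have $Z(K)=\lim_{\eps\downarrow0}Z(K+\eps B^n)$.
\end{lemma}

\begin{proof}
Fix $v\in\R^n$ and let $\phi(s):=Z(K+[0,s]v)$ for $s\ge0$. The bodies $K+[0,s]v$ and $K+[s,s+t]v$ have union $K+[0,s+t]v$ and intersection $K+sv$. Thus $\phi-\phi(0)$ is additive, and
\[
0\le\phi(m)=\phi(0)+m\bigl(\phi(1)-\phi(0)\bigr)
\]
for all positive integers $m$. It follows that $\phi(1)\ge\phi(0)$. Hence adding a segment, and therefore adding a zonotope, does not decrease $Z$. A ball is a limit of zonotopes, so upper semicontinuity gives $Z(K+\eps B^n)\ge Z(K)$. It also gives $\limsup_{\eps\downarrow0}Z(K+\eps B^n)\le Z(K)$.
\end{proof}

\subsection{The Parabolic Limit}

For a sequence $r_j\downarrow0$ put
\[
T_j(y,t):=(r_j^{-1}y,\,r_j^{-2}t),\qquad Z^j(M):=r_j^{-d}Z(T_j^{-1}M).
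\]
Each $Z^j$ is a non-negative valuation vanishing on $\cP^n$, so Lemmas~\ref{lem:add} and~\ref{lem:split} apply to it. If $x$ is a normal point of $K$, then $T_jK\to\epi q_{A_K(x)}$ in adapted coordinates.

Let $q:\R^d\to\R$ be convex and let $S\subset\R^d$ be compact. A sequence of convex bodies $M_j$ is \emph{admissible} for $(q,S)$ if $M_j\to\epi q$ and every neighbourhood of the graph of $q|_S$ contains $\Sigma(M_j)$ for large $j$.

\begin{lemma}\label{lem:gamma}
The sequence $(r_j)$ can be chosen such that there are numbers $W(q,S)\in[0,\infty]$ with the following properties.
\begin{enumerate}
\item[(a)] Every sequence admissible for $(q,S)$ satisfies $\limsup Z^j(M_j)\le W(q,S)$. This also holds for sequences defined only for infinitely many $j$.
\item[(b)] Some admissible sequence, called \emph{optimal}, satisfies $Z^j(M_j)\to W(q,S)$.
\item[(c)] If $q_i\to q$ locally uniformly, then $\limsup W(q_i,S)\le W(q,S)$.
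\item[(d)] $W(q,S)$ is increasing in $S$. It does not change if an affine function is added to $q$, or if a rigid motion of $\R^d$ is applied to both $q$ and $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $W(q,\emptyset):=0$. The pairs $(M,C)$ consisting of a non-empty closed convex set and a non-empty compact set form a separable metrizable space, with Kuratowski convergence for $M$ and Hausdorff convergence for $C$. Start with any sequence $r_j\downarrow0$. Define $\Phi_j(M,C):=-Z^j(M)$ if $M$ is compact and $\Sigma(M)\subset C$, and $\Phi_j(M,C):=\infty$ otherwise.

By the compactness theorem for $\Gamma$-convergence \cite[Theorem~8.5 and Propositions~6.8, 8.1]{DM93}, we may pass to a subsequence for which there is a lower semicontinuous function $\Phi$ with the following property: $\Phi(\xi)\le\liminf\Phi_j(\xi_j)$ whenever $\xi_j\to\xi$, and $\Phi_j(\xi_j)\to\Phi(\xi)$ for some $\xi_j\to\xi$. Let $C$ be the graph of $q|_S$ and put $W(q,S):=-\Phi(\epi q,C)$.

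For an admissible sequence we have $C\cup\Sigma(M_j)\to C$, which gives (a). Missing terms can be filled in with polytopes converging to $\epi q$. Such polytopes also show that $W\ge0$. Now (b), (c) and the monotonicity in $S$ follow.

The valuation $Z^j$ is invariant under $T_jRT_j^{-1}$ for every rigid motion $R$. These maps include all translations and all rotations about $e_n$. For $0\ne b\in\R^d$, let $R_j$ be the rotation through the angle $r_j\|b\|$ in the plane spanned by $b$ and $e_n$ which turns $b$ towards $e_n$. Then $T_jR_jT_j^{-1}$ converges to the shear $(y,t)\mapsto(y,t+b\cdot y)$. Applying these maps to optimal sequences and using (a), we obtain the rest of (d).
\end{proof}

We fix such a sequence $(r_j)$. The next lemma bounds $Z$ from below by packing small patches onto a given body.

\begin{lemma}\label{lem:pack}
Let $L\in\cK^n$ have interior points, and let $a:\partial L\to[0,\infty)$ be bounded and measurable. Suppose that for almost every $x$ with $a(x)>0$ the matrix $A=A_L(x)$ is positive definite, and that there are $h>0$, a convex function $q$ and a compact set $S\subset D:=\{q_A<h\}$ with
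\[
q>q_A\ \text{ on }S,\qquad q<h\ \text{ on }\partial D,\qquad W(q,S)>a(x)\,|D|.
\]
Then $Z(L)\ge\int_{\partial L}a\,\intd\cH^d$.
\end{lemma}

\begin{proof}
Let $x$ be a point as in the hypothesis which is also a Lebesgue point of $a$, and use adapted coordinates. Let $C_j:=L\cap\{t\le hr_j^2\}$, and let $M_j$ be the image under $T_j^{-1}$ of an optimal sequence for $(q,S)$. We have $T_jC_j\to\{q_A\le t\le h\}$. Hence $C_j$ has diameter $O(r_j)$, and $r_j^{-d}\cH^d(C_j\cap\partial L)\to|D|$. By convexity, $q<h$ on the closure of $D$. For all large $j$, it follows that
\begin{enumerate}
\item[(i)] the base $L\cap\{t=hr_j^2\}$ of the cap $C_j$ lies in $\inter M_j$,
\item[(ii)] $\Sigma(M_j)\subset\inter C_j$,
\item[(iii)] $Z(M_j)>\int_{C_j\cap\partial L}a\,\intd\cH^d$.
\end{enumerate}

The closed sets $C_j\cap\partial L$ shrink regularly to $x$. Let $\eps>0$ be small. By Vitali's covering theorem, there are finitely many caps $C^1,\dots,C^m$ of diameter less than $\eps$, with associated bodies $M^1,\dots,M^m$ satisfying (i)--(iii), such that the sets $C^i\cap\partial L$ are pairwise disjoint and
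\[
\sum_iZ(M^i)\ge\int_{\partial L}a\,\intd\cH^d-\eps .
\]
The caps themselves are pairwise disjoint. Indeed, if two closed half-spaces have a point of $L$ in common, then they have a ray from this point in common, and the ray meets $\partial L$.

Choose a polytope $P\subset L$ with $d_H(P,L)<\eps$ which contains all $\Sigma(M^i)$ in its interior, and put
\[
M:=\bigcap_iP^i,\qquad P^i:=P\setminus(C^i\setminus M^i).
\]
By (i), $P^i$ is closed. It is also convex, since a segment joining a point of $P\setminus C^i$ to a point of $P\cap C^i\cap M^i$ enters the cap at a point of the base, which lies in $M^i$.

The body $M$ coincides locally with $P$ outside the caps and along their bases. At its other points, it coincides locally with one of the sets $P\cap M^i$. By (ii), Lemma~\ref{lem:add} applies and gives $Z(M)=\sum_iZ(M^i)$.

Finally, every point of $P\cap C^i$ is within distance $\eps$ of a point of $P$ in the base of $C^i$, and the latter point belongs to $M$. Thus $d_H(M,L)\le2\eps$. The assertion follows from upper semicontinuity as $\eps\to0$.
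\end{proof}

As a first consequence,
\begin{equation}\label{eq:finite}
W(q,S)<\infty\qquad\text{if }q(y)\le\Lambda(1+\|y\|^2)\text{ for some }\Lambda>0.
\end{equation}
To see this, let $L$ be a ball of radius $1/(4\Lambda)$, so that $q_A(y)=2\Lambda\|y\|^2$. Add a constant to $q$ such that $q>q_A$ on $S$. For large $h$ we have $S\subset D$ and $q<h$ on $\partial D$. If $W(q,S)$ were infinite, Lemma~\ref{lem:pack} would apply to every constant $a$, which is impossible.

\begin{lemma}\label{lem:W}
Let $q:\R^d\to\R$ be convex, and fix a grid of closed cubes $\sigma$ in $\R^d$.
\begin{enumerate}
\item[(a)] $W(q,S)\le\sum_\sigma W(q,S\cap\sigma)$ for every compact set $S$.
\item[(b)] If $S_1,\dots,S_m$ are compact sets in the interiors of distinct cubes, then $W(q,\bigcup_iS_i)\ge\sum_iW(q,S_i)$.
\item[(c)] If $S$ is compact and convex, and the convex function $q'$ agrees with $q$ near $S$, then $W(q,S)=W(q',S)$.
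\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply Lemma~\ref{lem:split}, with $\delta=1/j$ and the valuation $Z^j$, to the $j$th term of an optimal sequence for $(q,S)$. The bodies attached to $\sigma\times\R$ are admissible for $(q,S\cap\sigma)$. For large $j$, all bodies attached to cubes missing $S$ are polytopes. Now use Lemma~\ref{lem:gamma}(a).

(b) Let $c_i$ be the centre of the cube containing $S_i$, and put $\ell_i(y):=2c_i\cdot y-\|c_i\|^2$. Then $\ell_i>\ell_k$ on $S_i$ for $k\neq i$. For $\eps>0$, let $(M_{j,i})_j$ be optimal for $(q+\eps\ell_i,S_i)$, and put $M_j:=\bigcap_iM_{j,i}$. For large $j$, the sets $\Sigma(M_{j,i})$ are disjoint, and $\Sigma(M_{j,i})\subset\inter M_{j,k}$ for $k\ne i$. Hence $Z^j(M_j)=\sum_iZ^j(M_{j,i})$ by Lemma~\ref{lem:add}. The sequence $(M_j)$ is admissible for $(q+\eps\max_i\ell_i,\bigcup_iS_i)$. Together with Lemma~\ref{lem:gamma}(d), this yields
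\[
W\Bigl(q+\eps\max_i\ell_i,\bigcup_iS_i\Bigr)\ge\sum_iW(q,S_i).
\]
Let $\eps\to0$ and use Lemma~\ref{lem:gamma}(c).

(c) Write $S_\rho$ for the closed $\rho$-neighbourhood of $S$, and choose $\rho>0$ such that $q=q'$ near $S_{3\rho}$. Let $(M_j)$ be optimal for $(q',S)$. The functions $v_j$ describing the lower boundaries of the $M_j$ converge to $q$ uniformly on $S_{3\rho}$.

Put $\psi:=\dist(\cdot,S)-\rho$ and fix $\eps>0$. Choose maxima $w_j$ of finitely many affine functions which converge to $q+\eps\psi$ locally uniformly. For large $j$, we have $w_j<v_j$ on $S_{\rho/2}$ and $w_j>v_j$ on $S_{3\rho}\setminus\inter S_{2\rho}$. So the function $\tilde v_j$ which equals $\max(v_j,w_j)$ on $S_{3\rho}$ and $w_j$ elsewhere is locally convex, and hence convex.

For large $j$, the body $M_j':=\epi\tilde v_j\cap[-j,j]^n$ satisfies $\Sigma(M_j')=\Sigma(M_j)$ and coincides with $M_j$ near this set. Thus $Z^j(M_j')=Z^j(M_j)$ by Lemma~\ref{lem:add}. Since $(M_j')$ is admissible for $(q+\eps\max(\psi,0),S)$, we get
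\[
W(q+\eps\max(\psi,0),S)\ge W(q',S).
\]
Let $\eps\to0$, and then exchange the roles of $q$ and $q'$.
\end{proof}

We can now define the density.

\begin{proposition}\label{prop:F}
There is a continuous symmetric function $f:[0,1]^d\to[0,\infty)$ whose boundary density $F$ satisfies
\begin{equation}\label{eq:WF}
W(q_A,S)=F(A)\,|S|
\end{equation}
for all positive semidefinite $A$ and all compact convex sets $S\subset\R^d$.
\end{proposition}

\begin{proof}
A translate of $q_A$ differs from $q_A$ by an affine function. Hence $W(q_A,\cdot)$ is translation invariant. By \eqref{eq:finite}, it is finite. Put $w(t):=W(q_A,tQ)$ and $F(A):=w(1)$.

For a compact convex set $S$, let $N^+(t)$ be the number of cubes of a grid of mesh $t$ which meet $S$. Let $N^-(t)$ be the number of cubes of a grid of mesh $t+t^2$ which lie in $S$. By Lemma~\ref{lem:W}(a) and (b),
\[
N^-(t)\,w(t)\le W(q_A,S)\le N^+(t)\,w(t).
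\]
Moreover, $t^dN^\pm(t)\to|S|$ as $t\to0$. The case $S=Q$ shows that $t^{-d}w(t)\to F(A)$, and then \eqref{eq:WF} follows for all $S$.

By \eqref{eq:WF} and Lemma~\ref{lem:gamma}(d), $F$ is invariant under conjugation with $\mathrm{SO}(d)$. So it is a symmetric function of the eigenvalues. By Lemma~\ref{lem:gamma}(c), it is upper semicontinuous.

We show that $F$ is concave in each eigenvalue. Let $A_1,A_2$ be diagonal, positive semidefinite matrices which differ only in the first entry. Let $A=\theta A_1+(1-\theta)A_2$ with rational $\theta\in(0,1)$. There is a $1$-periodic $C^1$ function $\psi$ on $\R$ such that $q_A(y)+\psi(y_1)$ has Hessian $A_1$ for $0<y_1<\theta$ and Hessian $A_2$ for $\theta<y_1<1$. The functions
\[
q^m(y):=q_A(y)+m^{-2}\psi(my_1)
\]
are convex and converge uniformly to $q_A$. Divide $Q$ into equal cubes on each of which $q^m$ is, up to an affine function, one of $q_{A_1}$ and $q_{A_2}$. Apply Lemma~\ref{lem:W}(b) and (c) to slightly smaller concentric cubes, and use \eqref{eq:WF}. This gives
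\[
W(q^m,Q)\ge\theta F(A_1)+(1-\theta)F(A_2).
\]
By Lemma~\ref{lem:gamma}(c), the same lower bound holds for $F(A)$. Upper semicontinuity of $F$ extends it to all $\theta\in[0,1]$. Now Lemma~\ref{lem:ext} provides $f$.
\end{proof}

\subsection{The Proof of the Classification}

\begin{proof}[Proof (Theorem~\ref{thm:rep})]
Let $f$ and $F$ be as in Proposition~\ref{prop:F}. In particular, $F$ is continuous.

\emph{Step 1. If $K$ has interior points, then}
\begin{equation}\label{eq:lower}
Z(K)\ge\int_{\partial K}F(A_K)\,\intd\cH^d .
\end{equation}

First suppose that $A_K$ is positive definite almost everywhere. For a positive definite $A$ and $\tau\in(0,1)$, take
\[
h=1,\qquad S=\{q_A\le\tau\},\qquad q=q_{\tau A}+c,\qquad\text{where }\tau(1-\tau)<c<1-\tau .
\]
Then $q>q_A$ on $S$ and $q<1$ on $\partial D$. By \eqref{eq:WF}, $W(q,S)=\tau^{d/2}F(\tau A)|D|$, which tends to $F(A)|D|$ as $\tau\to1$. Hence Lemma~\ref{lem:pack} applies to $a=(1-1/m)\min(F(A_K),m)$ for every positive integer $m$. Letting $m\to\infty$, we obtain \eqref{eq:lower}.

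In general, assume $0\in\inter K$ and let $g$ be the gauge function of $K$. For $\eps\ge0$, put $g_\eps:=g+\eps\|\cdot\|$ and $K_\eps:=\{g_\eps\le1\}$. For almost all $u\in\Sn$, the function $g$ is twice differentiable at $u$. For such $u$, the point $x_\eps:=u/g_\eps(u)$ is a normal point of $K_\eps$, and $A_{K_\eps}(x_\eps)$ is the restriction of $D^2g_\eps(x_\eps)/\|\nabla g_\eps(x_\eps)\|$ to the tangent hyperplane. This form is positive definite for $\eps>0$, and its eigenvalues are continuous at $\eps=0$. By the first case,
\[
Z(K_\eps)\ge\int_{\Sn}F\bigl(A_{K_\eps}(x_\eps)\bigr)\,\frac{\|\nabla g_\eps(u)\|}{g_\eps(u)^{n}}\,\cH^d(\intd u),\qquad\eps>0.
\]
Since $K_\eps\to K$, upper semicontinuity and Fatou's lemma give \eqref{eq:lower}.

\emph{Step 2. If $K=K_0+\rho B^n$ with $K_0\in\cK^n$ and $\rho>0$, then equality holds in \eqref{eq:lower}.}

Let $\sigma_j(z):=z+r_j[-\frac12,\frac12]^n$, and define
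\[
\zeta_j(z):=\lim_{\delta\downarrow0}\sup\bigl\{Z(M):d_H(M,K)\le\delta,\ \Sigma(M)\subset\partial K\cap(\sigma_j(z)+\delta B^n)\bigr\}.
\]
The function $\zeta_j$ is bounded and upper semicontinuous, and $\zeta_j(z)=0$ if $\sigma_j(z)$ misses $\partial K$. By Lemma~\ref{lem:split}, $Z(K)$ is at most the sum of $\zeta_j$ over any translate of the lattice $r_j\mathbb Z^n$. Averaging over the translates gives
\[
Z(K)\le r_j^{-n}\int_{\R^n}\zeta_j(z)\,\intd z.
\]
Let $\nu$ be the outer unit normal of $K$, which is Lipschitz with constant $1/\rho$. Every $z$ with $\zeta_j(z)>0$ has the form $x+r_js\,\nu(x)$ with $x\in\partial K$ and $|s|\le\sqrt n$. Put $\psi_j(x,s):=r_j^{-d}\zeta_j(x+r_js\,\nu(x))$. The area formula yields
\begin{equation}\label{eq:average}
Z(K)\le\Bigl(1+\frac{\sqrt n\,r_j}{\rho}\Bigr)^d\int_{\partial K}\int_{-\sqrt n}^{\sqrt n}\psi_j(x,s)\,\intd s\,\cH^d(\intd x).
\end{equation}

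For given $j,x,s$, choose a body $M$ which satisfies the two conditions in the definition of $\zeta_j(x+r_js\,\nu(x))$ with $\delta=r_j^3$, and for which $r_j^{-d}Z(M)\ge\psi_j(x,s)-r_j$. Use coordinates adapted to $x$. Then $d_H(T_jM,T_jK)\le r_j$ for large $j$. The points $(y,t)\in\Sigma(M)$ lie on $\partial K$ at distance $O(r_j)$ from $x$. Since $K$ contains a ball of radius $\rho$ through $x$, they satisfy $0\le t\le\|(y,t)\|^2/(2\rho)=O(r_j^2)$. Thus $\Sigma(T_jM)$ is a subset of $\partial T_jK$ which is bounded uniformly in $j,x,s$.

We claim that the functions $\psi_j$ are uniformly bounded. Otherwise, $\psi_j(x_j,s_j)\to\infty$ along a subsequence. In coordinates adapted to $x_j$, the bodies $T_jK$ lie in $\{t\ge0\}$ and contain the images of the inner balls. Along a further subsequence, they therefore converge to $\epi q$ for a convex function $q$ with $0\le q(y)\le\|y\|^2/(2\rho)$. The corresponding bodies $T_jM$ are admissible for $(q,S)$, where $S$ is a large ball. Then Lemma~\ref{lem:gamma}(a) contradicts \eqref{eq:finite}.

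Now fix $s$ and a normal point $x$, and let
\[
S(x,s):=\bigl(s\,\nu(x)+[-\tfrac12,\tfrac12]^n\bigr)\cap\nu(x)^\perp,
\]
regarded as a subset of $\R^d$ by means of the adapted coordinates. For the points of $\Sigma(M)$ we have $t/r_j\to0$, so all limits of $y/r_j$ lie in $S(x,s)$. Hence the bodies $T_jM$ are admissible for $(q_{A_K(x)},S(x,s))$. By Lemma~\ref{lem:gamma}(a) and \eqref{eq:WF},
\[
\limsup_{j\to\infty}\psi_j(x,s)\le F(A_K(x))\,|S(x,s)|.
\]
The integral of $|S(x,s)|$ over $s$ is the volume of the unit cube. So Fatou's lemma, applied to \eqref{eq:average}, gives the reverse of \eqref{eq:lower}.

\emph{Step 3. Arbitrary bodies.}
Let $K\in\cK^n$ and $\eps>0$. By Step 2, \eqref{eq:parallel} and the definition of the boundary density,
\[
Z(K+\eps B^n)=\int_{\partial(K+B^n)}f\Bigl(\frac{\lambda_1}{1+\eps\lambda_1},\dots,\frac{\lambda_d}{1+\eps\lambda_d}\Bigr)\prod_{i=1}^d(1+\eps\lambda_i)\,\intd\cH^d .
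\]
As $\eps\to0$, the right-hand side tends to $Z_f(K)$, since $f$ is continuous on the closed cube. The left-hand side tends to $Z(K)$ by Lemma~\ref{lem:par}. Thus $Z=Z_f$.

If $K$ is an $n$-dimensional polytope, then each vertex of $[0,1]^d$ is, up to a permutation, the value of $\lambda$ on a set of positive measure. As $f\ge0$ and $Z_f(K)=0$, the function $f$ vanishes at all vertices.
\end{proof}

\begin{proof}[Proof (Theorem~\ref{thm:main})]
Let $Z$ be an upper semicontinuous, rigid motion invariant valuation. Its restriction to $\cP^n$ is Borel measurable. By Lemma~\ref{lem:knoerr}, there are constants $c_j$ such that $Z-\sum_jc_jV_j$ vanishes on $\cP^n$. Theorem~\ref{thm:rep} applies to this difference. Together with \eqref{eq:steiner}, it gives $Z=c_nV_n+Z_f$ for a continuous symmetric function $f$. Since $Z_f$ is upper semicontinuous, $f$ is Morrey concave by Lemma~\ref{lem:nec}(a).

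Conversely, let $f$ be continuous, symmetric and Morrey concave. Then $Z_f$ is upper semicontinuous by Lemma~\ref{lem:suff}. To see that it is a valuation, let $K$, $L$ and $K\cup L$ be convex bodies, and write $p_K$ for the metric projection onto $K$. On the set $\{\dist(\cdot,K)\le\dist(\cdot,L)\}$ we have $p_{K\cup L}=p_K$ and $p_{K\cap L}=p_L$. On this set, the hypersurfaces $\partial((K\cup L)+B^n)$ and $\partial(K+B^n)$ therefore coincide together with their normal fields. Hence their curvatures coincide almost everywhere. The same holds for $K\cap L$ and $L$. On the complementary set, $K$ and $L$ exchange their roles. Integration gives the valuation property.

Finally, $c=\lim_{t\to\infty}t^{-n}Z(t[0,1]^n)$ is determined by $Z$, and then $f$ is determined by Lemma~\ref{lem:nec}(c).
\end{proof}

\section{The Proofs of the Special Cases and the Crofton Formulae}\label{sec5}

\begin{proof}[Proof (Corollary~\ref{cor:affine})]
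By Lemma~\ref{lem:knoerr}, the valuation equals $\sum_jc_jV_j$ on $\cP^n$. Each homogeneous term is $\mathrm{SL}(n)$ invariant, so $c_j=0$ for $0<j<n$. After subtracting $c_0V_0+c_nV_n$, we are in the situation of Theorem~\ref{thm:rep}.

For $X\in\mathrm{GL}(d)$ with $\det X>0$, the map $(y,t)\mapsto(Xy,t/\det X)$ belongs to $\mathrm{SL}(n)$ and commutes with all $T_j$. It takes $\epi q_I$ to $\epi q_A$, where $A=(XX^{\top})^{-1}/\det X$. Hence \eqref{eq:WF} gives $F(I)=F(A)\det X$. Every positive definite $A$ arises in this way, and $\det A=(\det X)^{-(n+1)}$. So $F(A)=F(I)(\det A)^{1/(n+1)}$, and by continuity $f=F(I)\,b_0^{1/(n+1)}b_d^{n/(n+1)}$.
\end{proof}

\begin{proof}[Proof (Corollary~\ref{cor:hom})]
Write $Z=cV_n+Z_f$. If $c\ne0$, the bound $Z_f(tK)=O(t^d)$ forces $\alpha=n$ and $Z_f=0$. Let $c=0$. By \eqref{eq:density} and Lemma~\ref{lem:nec}(c), the boundary density satisfies
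\[
t^\alpha F(A)=t^dF(A/t)
\]
for all positive definite $A$ and all $t>0$. As $t\to\infty$, we have $F(A/t)\to F(0)$. As $t\to0$, we have $t^dF(A/t)\to f(1,\dots,1)\det A$. Since $F\neq0$, it follows that $0\le\alpha\le d$. Moreover, $F$ is constant if $\alpha=d$, and a multiple of the determinant if $\alpha=0$.

For $0<\alpha<d$, the function $f=b_0^{1-\alpha/d}b_d^{\alpha/d}$ is of the form \eqref{eq:examples}. It is also the function provided by Theorem~\ref{thm:main} for $K\mapsto t^{-\alpha}Z_f(tK)$, as one sees from its boundary density $(\det A)^{1-\alpha/d}$ and Lemma~\ref{lem:nec}(c). So $Z_f$ is homogeneous of degree $\alpha$. It vanishes on polytopes but not on balls.
\end{proof}

\begin{proof}[Proof (Theorem~\ref{thm:crofton})]
Denote the Crofton integral by $J(K)$. Let $E=L+t$, where $t$ is not a boundary point of the projection of $K$ to $L^\perp$. This excludes only a null set of flats. If $K_m\to K$, then either $K_m\cap E\to K\cap E$, or all these sections are eventually empty. By Theorem~\ref{thm:main} in $E$,
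\[
\limsup_{m\to\infty}Z_{f,E}(K_m\cap E)\le Z_{f,E}(K\cap E).
\]
Applied to moved copies of $K$, this shows that the integrand is measurable. The integrands are uniformly bounded and vanish unless $E$ meets a fixed ball. By Fatou's lemma, $J$ is upper semicontinuous. It is clearly a rigid motion invariant valuation, and $J(tK)=O(t^{n-1})$ as $t\to\infty$. Theorem~\ref{thm:main} gives $J=Z_g$ with $g$ continuous, symmetric and Morrey concave.

To identify $g$, let $K$ be of class $C^2_+$ and fix $L\in G(n,k)$. At $x\in\partial K$, let $s$ be the length of the projection of the unit normal to $L$, and let $U$ be the intersection of $L$ with the tangent hyperplane. If $s>0$, the section through $x$ parallel to $L$ has second fundamental form $s^{-1}A_K(x)|_U$, by Meusnier's theorem. The projection $\partial K\to L^\perp$ has Jacobian $s$. So the coarea formula gives
\[
\int_{L^\perp}Z_{f,L+t}\bigl(K\cap(L+t)\bigr)\,\intd t=\int_{\partial K}F\bigl(s^{-1}A_K|_U\bigr)\,s\,\intd\cH^{n-1}.
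\]
For fixed $x$ and $L$ distributed according to $\nu_k$, the subspace $U$ is uniformly distributed and independent of $s$. The density of $s$ on $[0,1]$ is
\[
\frac{\omega_k\omega_{n-k}}{\omega_n}\,s^{k-1}(1-s^2)^{\frac{n-k-2}2}.
\]
Moreover, $F(s^{-1}A|_U)=O(s^{1-k})$, locally uniformly in $A$. This justifies the use of Fubini's theorem and shows that $\widehat F$ is continuous. We obtain $Z_g(K)=\int_{\partial K}\widehat F(A_K)\,\intd\cH^{n-1}$ for all $K$ of class $C^2_+$. By Lemma~\ref{lem:nec}(c), $\widehat F$ is the boundary density of $g$.
\end{proof}

\section{Concavity Properties of the Integrands}\label{sec6}

It remains to prove three lemmas. The first one concerns the behaviour at the boundary of the cube.

\begin{lemma}\label{lem:ext}
Let $F:[0,\infty)^d\to[0,\infty)$ be upper semicontinuous and concave in each variable. Then
\[
f(\lambda):=F\Bigl(\frac{\lambda_1}{1-\lambda_1},\dots,\frac{\lambda_d}{1-\lambda_d}\Bigr)\prod_{i=1}^d(1-\lambda_i),\qquad\lambda\in[0,1)^d,
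\]
has a continuous extension to $[0,1]^d$.
\end{lemma}

\begin{proof}
A non-negative concave function $\phi$ on $[0,\infty)$ is increasing, and $\phi(k)/k$ is decreasing. So, as functions of $\lambda_i$, the quotient $f/(1-\lambda_i)$ is increasing and the quotient $f/\lambda_i$ is decreasing.

Fix $\lambda^0\in[0,1]^d$, and let $\lambda\in(0,1)^d$ tend to $\lambda^0$. If $0<\lambda_i^0<1$, the two monotonicity properties show that replacing $\lambda_i$ by $\lambda_i^0$ changes $f(\lambda)$ by a factor tending to $1$. With these coordinates fixed, the quotient
\[
f(\lambda)\Big/\Bigl(\prod_{\lambda_i^0=0}(1-\lambda_i)\prod_{\lambda_i^0=1}\lambda_i\Bigr)
\]
decreases whenever one of the remaining coordinates moves towards its limit. So it converges to its infimum.

Thus the restriction of $f$ to $(0,1)^d$ has a finite limit $\bar f(\lambda^0)$ at every point of the closed cube, and $\bar f$ is continuous. For $\lambda^0\in[0,1)^d$, monotonicity gives $f(\lambda^0)\le\bar f(\lambda^0)$, and upper semicontinuity gives the reverse inequality.
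\end{proof}

The other two lemmas adapt the classical arguments of Morrey and Meyers \cite{Mor52,Mey65} to convex hypersurfaces. The last proof uses the blow-up method of Fonseca and M\"uller \cite{FM92}.

\begin{lemma}\label{lem:nec}
Let $f$ be continuous and symmetric on $(0,1)^d$.
\begin{enumerate}
\item[(a)] If $Z_f$ is upper semicontinuous on the set of bodies of class $C^2_+$, then $f$ is Morrey concave.
\item[(b)] If $f$ is Morrey concave, then it is concave in each variable.
\item[(c)] If $Z_f$ vanishes on all bodies of class $C^2_+$, then $f=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $A$ and $\varphi$ be as in \eqref{eq:morrey}, and extend $\varphi$ periodically. Choose an ellipsoid $K$ such that $\partial(K+B^n)$ is, near the origin, the graph of a function $u(y)=q_A(y)+O(\|y\|^3)$. For small $\rho>0$ and a positive integer $m$, replace $u$ on $\rho Q$ by
\[
u(y)+(\rho/m)^2\varphi(my/\rho).
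\]
As $\rho\to0$, the principal curvatures of the new graph differ from the eigenvalues of $A+D^2\varphi(my/\rho)$ by $o(1)$, uniformly in $y$ and $m$. For small $\rho$, the new hypersurface is therefore smooth with principal curvatures in $(0,1)$. So it bounds a body $K_m+B^n$ with $K_m$ of class $C^2_+$, and $K_m\to K$ as $m\to\infty$. Uniformly in $m$,
\[
Z_f(K_m)-Z_f(K)=\rho^d\Bigl(\int_Qf(A+D^2\varphi)\,\intd y-f(A)+o(1)\Bigr),\qquad\rho\to0.
\]
For each small $\rho$, the upper limit of the left-hand side as $m\to\infty$ is at most zero. This proves \eqref{eq:morrey}.

(b) Let $A$ be diagonal, and let $\psi$ be smooth and $1$-periodic. Suppose that the matrices $A_s:=A+\psi''(s)\operatorname{diag}(1,0,\dots,0)$ have their spectrum in $(0,1)$. Apply \eqref{eq:morrey} to $\varphi(y)=\chi(y)m^{-2}\psi(my_1)$, where $\chi\in C_c^\infty(\inter Q)$, $0\le\chi\le1$, and $m$ is large. Letting first $m\to\infty$ and then $\chi\uparrow1$, we get $\int_0^1f(A_s)\,\intd s\le f(A)$. Every smooth periodic function with mean zero is of the form $\psi''$. Approximating functions with two values, we obtain concavity in the first variable.

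(c) By (a) and (b), applied to $f$ and $-f$, the function $f$ is affine in each variable. Hence $f=\sum_ja_jb_j$. By \eqref{eq:steiner}, $\sum_ja_j\omega_{n-j}V_j$ vanishes on all balls, so all $a_j$ are zero.
\end{proof}

\begin{lemma}\label{lem:suff}
If $f$ is continuous, symmetric and Morrey concave on $[0,1]^d$, then $Z_f$ is upper semicontinuous on $\cK^n$.
\end{lemma}

\begin{proof}
Let $K_m\to K$, and put $L_m:=K_m+B^n$ and $L:=K+B^n$. Let $\eta_m$ be the signed measure on $\partial L_m$ with density $f(A_{L_m})$ with respect to $\cH^d$. Passing to a subsequence, we may assume that $Z_f(K_m)$ converges to its upper limit and that $\eta_m$ converges weakly to a measure $\eta$. The surface measures of the $L_m$ converge weakly to that of $L$. Hence $\eta$ has a bounded density $h$ with respect to $\cH^d$ on $\partial L$. It suffices to prove $h(x)\le f(A)$, where $A=A_L(x)$, at every normal point $x$ which is a Lebesgue point of $h$.

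In coordinates adapted to $x$, the boundaries of $L$ and $L_m$ are locally the graphs of convex $C^{1,1}$ functions $u$ and $u_m$, with $u_m\to u$ in $C^1$. For a fixed small $\rho$, the $\eta_m$-measure of the graph of $u_m$ over $\rho Q$ converges to the $\eta$-measure of the graph of $u$ over $\rho Q$. So we can choose $\rho_i\to0$ and $m_i\to\infty$ such that
\[
v_i(y):=\rho_i^{-2}u_{m_i}(\rho_iy)\to q_A(y)\quad\text{in }C^1(Q),\qquad
\int_Qf(\Lambda_i(y))\,\intd y\to h(x).
\]
Here $\Lambda_i(y)\in[0,1]^d$ is the vector of principal curvatures of $L_{m_i}$ above $\rho_iy$. The gradients of $u_{m_i}$ on $\rho_iQ$ tend to zero uniformly. Hence the eigenvalues of $D^2v_i$ differ from $\Lambda_i$ by $o(1)$, uniformly almost everywhere.

Fix $\theta\in(0,\frac12)$ and $\chi\in C_c^\infty(\inter Q)$ with $0\le\chi\le1$. Put
\[
A_\theta:=(1-2\theta)A+\theta I,\qquad\varphi_i:=(1-2\theta)\chi\cdot(v_i-q_A).
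\]
Since $v_i-q_A\to0$ in $C^1(Q)$, we have, uniformly almost everywhere,
\[
A_\theta+D^2\varphi_i=(1-\chi)A_\theta+\chi\bigl((1-2\theta)D^2v_i+\theta I\bigr)+o(1).
\]
For large $i$, these matrices have their spectrum in $[\theta/2,1-\theta/2]$. This property is preserved when $\varphi_i$ is mollified. So \eqref{eq:morrey} and dominated convergence give
\[
\int_Qf(A_\theta+D^2\varphi_i)\,\intd y\le f(A_\theta).
\]
Let $i\to\infty$, then $\chi\uparrow1$, and then $\theta\to0$. Since $f$ is uniformly continuous, we obtain $h(x)\le f(A)$.
\end{proof}

\end{document}
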